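# A deterministic O(k²)-competitive k-server algorithm with poly(k) time and memory

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm for the $k$-server problem that is $O(k^2)$-competitive on every metric space. Its memory and its worst-case number of operations per request are polynomial in $k$. They do not depend on the number of points, the aspect ratio, or the number of past requests. The best previous ratio under these resource bounds was $2k^4$, achieved by a randomized algorithm. A simpler variant of our algorithm is $O(k^3)$-competitive and stores only $O(k)$ words.

## 1. Introduction

In the $k$-server problem, $k$ servers occupy points of a metric space $(V,d)$. Requests arrive online, and each must be served by moving a server to it. The cost is the total distance travelled. An algorithm is $c$-competitive if its cost is at most $c\cdot\mathrm{OPT}$ plus a constant, where OPT is the offline optimum.

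Call an algorithm *efficient* if the number of words it stores and the number of operations it performs per request are bounded by a polynomial in $k$ alone. A word holds a point or a number. An operation is a distance query, an arithmetic operation, a comparison, or rounding up to a power of two.

### Previous results

No deterministic algorithm has ratio below $k$ [12]. The work function algorithm has ratio at most $2k-1$ [11], and was recently shown to achieve $k$ [8]. However, its known implementations need time per request that is exponential in $k$ or grows with the history (see the discussion in [9]). Efficient deterministic algorithms are known in special cases, such as trees [4] and two servers [10].

For general metrics and general $k$, the benchmark efficient algorithm is the randomized algorithm Harmonic of Raghavan and Snir [14]. Its ratio is at least $k(k+1)/2$ [14]. Bartal and Grove [2] proved an upper bound of $O(2^k\log k)$. In November 2026, Huang [9] improved this to $2k^4$, and described it as the first guarantee in which both the ratio and the response time are polynomial in $k$ alone.

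There are also polynomial-time randomized algorithms against oblivious adversaries on finite metrics [6, 13], with ratio as small as $O(\log^2k)$ [13]. Their running-time bounds depend on the size of the metric.

To my knowledge, it was open whether any efficient deterministic algorithm has a ratio polynomial in $k$.

### New results

We answer this question and also improve the best ratio of any efficient algorithm, randomized or not. Assume $k\ge2$, and let $\Sigma_0$ be the sum of the pairwise distances between the initial server positions.

**Theorem 1.** There is a deterministic online algorithm whose cost on every metric space is at most
$$33288\,k^2\cdot\mathrm{OPT}+456\,k\,\Sigma_0 .$$
It stores $O(k^2\log k)$ words between requests and uses $O(k^3\log^2k)$ operations per request in the worst case.

**Theorem 2.** There is a deterministic online algorithm whose cost on every metric space is at most
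$$963\,k^3\cdot\mathrm{OPT}+6k\,\Sigma_0 .$$
It stores $O(k)$ words between requests and uses $O(k^3)$ operations per request in the worst case.

Up to a constant factor, Theorem 1 deterministically attains the best ratio that Harmonic could have. The constants are not optimized.

### Method and credit

Our pruning rule can be stated in the language of Agaev and Chebotarev [1], who describe a digraph by its *maximum out forests*, the spanning diverging forests with the fewest roots. They show that the root sets of these forests are exactly the minimal sets from which every vertex is reachable. They call the number of roots the *forest dimension*.

We put a domination relation on past requests and retain only the roots of a maximum out forest. An offline solution is itself a spanning forest of the requests with $k$ roots. So a forest dimension above $k$ certifies offline cost, which pays for advancing a clock until the dimension drops again.

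The retained roots guide the construction of an evolving tree, on which we run Double Coverage [4]. Three other ideas have precedents:

- Dynamic tree embeddings whose changes are charged to the optimum appear in [3].
- Embeddings whose distances may decrease over time are studied in [7].
- Our summaries resemble those for sliding-window $k$-center [5].

## 2. Conventions

Treat the initial positions as requests $1,\dots,k$. The actual requests are $k+1,\dots,N$. We identify a request with its index and write $d(i,j)$ for the distance between the locations of $i$ and $j$.

Round $j$ processes request $j$. Rounds $1,\dots,k$ only initialize the data structures.

Fix an optimal offline solution. By the triangle inequality, we may assume that each request is assigned to one server, and that servers move only to their assigned requests. For $j>k$, let $\pi(j)$ be the preceding request of the same server. The arcs $\pi(j)\to j$ form a spanning forest of $k$ paths. Put
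$$O_j=\sum_{k<i\le j}d(\pi(i),i),$$
so that $O_N=\mathrm{OPT}$.

**Lemma 3.**

(a) Any $k+1$ requests include two, $p<q$, with $d(p,q)\le O_q-O_p$.

(b) If $2k$ requests in $\{p,\dots,j\}$ have pairwise distances greater than $\delta$, then $O_j-O_p\ge k\delta$.

*Proof.* For (a), two of the requests lie on the same path.

For (b), list the chosen requests along each path. There are at least $2k-k=k$ consecutive pairs. They are joined by arc-disjoint subpaths, each longer than $\delta$, whose arcs end in $\{p+1,\dots,j\}$. ∎

**Lemma 4.** Suppose a sequence of points has consecutive distances at most $\lambda$ and is covered by $n$ balls of radius $\rho$. Then its endpoints are at distance at most $n(2\rho+\lambda)$.

*Proof.* Assign each point to a ball containing it. Call two balls adjacent if they are assigned consecutive points. Adjacent balls have centers within $2\rho+\lambda$ of each other. The balls of the two endpoints are joined by at most $n-1$ adjacencies. The distance is therefore at most $(n-1)(2\rho+\lambda)+2\rho$. ∎

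## 3. From links to a server algorithm

A *link scheme* is a deterministic online procedure that does two things in round $j$.

First, it assigns request $j$ a time $t_j$. The times are nondecreasing, with $t_0=t_1=\dots=t_k=0$. During round $j$, the *age* of a request $p\le j$ is $a_p=t_j-t_p$.

Second, it creates *links* between distinct requests in $\{1,\dots,j\}$. A link between $p$ and $q$ has a real *height*, which must be at least $\max(-t_p,-t_q)$. Its *length* is $d(p,q)$. Links are permanent in the analysis, although the algorithm will not store them all.

For $p\ne q$, let $m_j(p,q)$ be the infimum of those $h$ for which, after round $j$, a path of links of height at most $h$ joins $p$ to $q$. Set $m_j(p,p)=-t_p$. Then $m_j(p,q)$ is nonincreasing in $j$, and
$$m_j(p,q)\ge\max(-t_p,-t_q),\qquad m_j(p,r)\le\max\{m_j(p,q),m_j(q,r)\}.$$

We will construct schemes with three properties:

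- **(A)** $m_j(i,j)+t_i\le\alpha(t_j-t_i)+\beta\,d(i,j)$ for all $i<j$.
- **(B)** $d(p,q)\le\gamma\,(m_j(p,q)+t_j)$ for all $p,q\le j$.
- **(C)** $t_j\le64\,O_j$ for all $j$.

### The tree

Give each request $p\le j$ a vertical ray $\{(p,h):h\ge-t_p\}$. Identify $(p,h)$ with $(q,h)$ whenever $h\ge m_j(p,q)$.

By the inequalities above, this is an equivalence relation. By (A), any two rays eventually merge. The result is a metric tree $T_j$ with distance
$$D_j\big((p,g),(q,h)\big)=2\max\{g,h,m_j(p,q)\}-g-h. \tag{1}$$

A pair $(p,h)$ also names a point of every later tree. By (1), distances between such points never increase. Write $\hat p=(p,-t_p)$ for the foot of the ray of $p$.

### Double Coverage

Suppose $k$ servers on a metric tree receive a request $x$. A server is *active* if no other server lies on its path to $x$. Among coincident servers, ties are broken so that only one can be active. Double Coverage moves all currently active servers toward $x$ at unit speed until one arrives.

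For configurations $S$ and $A$ of $k$ tree points, let $M(S,A)$ be their minimum matching distance. Let $\Sigma(S)$ be the sum of the pairwise distances in $S$, and put
$$\Phi=kM(S,A)+\Sigma(S).$$

**Fact (Chrobak and Larmore [4]).** If $A$ contains $x$, then serving $x$ decreases $\Phi$ by at least the total distance moved by Double Coverage.

Here is the calculation. Some minimum matching pairs $x$ with an active server. So with $b$ active servers, $M$ changes at rate at most $b-2$. The sum $\Sigma$ changes at rate $-b(b-1)+(k-b)(2-b)$. Hence $\Phi$ changes at rate at most $-b$.

### The server algorithm

Each real server has a virtual copy in the tree. After round $k$, the copies are at $\hat1,\dots,\hat k$. In each round $j>k$:

1. Update the link scheme.
2. Serve $\hat j$ by Double Coverage in $T_j$.
3. Move to request $j$ the real server whose copy served $\hat j$. No other real server moves.

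**Proposition 5.** Under (A), (B) and (C), the cost is at most
$$\gamma k\big(64(2\alpha+1)k+2\beta\big)\,\mathrm{OPT}+2\beta\gamma\,\Sigma_0 .$$

*Proof.* By (1) and (A), for $i<j$,
$$D_j(\hat i,\hat j)=2m_j(i,j)+t_i+t_j\le(2\alpha+1)(t_j-t_i)+2\beta\,d(i,j). \tag{2}$$

Give the offline servers virtual copies too, and let $A$ be their configuration. In round $j$, after the tree is updated, the appropriate offline copy moves from the foot of $\pi(j)$ to $\hat j$.

The time differences telescope along each of the $k$ offline paths. By (2) and (C), the offline copies move a total distance of at most
$$L=\big(64(2\alpha+1)k+2\beta\big)\,\mathrm{OPT}.$$

Now consider $\Phi\ge0$.

- After round $k$, it is at most $2\beta\Sigma_0$, by (2).
- Updating the tree cannot increase it, since no distance increases.
- An offline move increases it by at most $k$ times the length of the move.
- Double Coverage decreases it by at least its own movement.

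So the online copies move at most $kL+2\beta\Sigma_0$ in total.

Finally, suppose a real server moves from request $p$ to request $j$. Since round $p$, its copy has travelled from $\hat p$ to $\hat j$. Each part of this journey was measured in a tree whose distances are at least those of $T_j$. The copy therefore travelled at least
$$D_j(\hat p,\hat j)=2m_j(p,j)+t_p+t_j\ \ge\ m_j(p,j)+t_j\ \ge\ d(p,j)/\gamma .$$
Different real moves are charged to disjoint journeys, which proves the bound. ∎

### Storing the tree

**Lemma 6.** Suppose the scheme retains sets $P_j\subseteq P_{j-1}\cup\{j\}$ of at most $n$ requests, where $n\ge k$. Suppose all links of round $j$ lie within $P_{j-1}\cup\{j\}$ and involve at most $e$ pairs. Given the infimum of the new heights for each pair, the server algorithm needs $O(n)$ further stored words and
$$O\big((n+e)\log n+kn+k^3\big)$$
further operations per round.

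*Proof.* Store each virtual position as a pair $(p,h)$, and call $p$ its label. Let $Q_j$ consist of $P_j$ and the current labels. We maintain a weighted spanning tree on $Q_j$ in which the largest weight on the path from $p$ to $q$ is $m_j(p,q)$.

All new links lie within $Q_{j-1}\cup\{j\}$. A path of links between members of this set splits into new links and old subpaths with endpoints in $Q_{j-1}$. So a minimum spanning tree of the stored edges and the new links represents $m_j$ on this set. Kruskal's algorithm finds it in $O((n+e)\log n)$ operations.

Double Coverage takes place in the union of $k+1$ rays, those of the labels and that of $j$. Their merge heights are found in $O(kn)$ operations. This subtree has $O(k)$ branch points. The active set changes only when a server reaches a branch point or the request. There are $O(k^2)$ such events, each handled in $O(k)$ operations. The new labels are chosen among the same $k+1$ rays.

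To discard the requests outside $Q_j$, process the spanning tree's edges in increasing order. Whenever two merging components both meet $Q_j$, record an edge of the current weight between a member of $Q_j$ in each. The recorded edges represent $m_j$ on $Q_j$. ∎

## 4. The clock and the roots

We maintain a set of requests called *roots*. Write $Z_j$ for this set after round $j$, with $Z_0=\varnothing$. Each root $p$ carries a number $\theta_p$, called its *mark*.

Draw an arc $q\to p$ between distinct roots when
$$d(p,q)\le\theta_q-\theta_p .$$
To *prune*, repeatedly delete a root that has an arc from another remaining root. After pruning, any two distinct roots satisfy
$$|\theta_p-\theta_q|<d(p,q). \tag{3}$$

The arc relation is transitive. Hence the survivors are mutually unreachable, and every deleted vertex is reachable from them. In the language of [1, Section 4], pruning retains the roots of a maximum out forest.

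**Root deadline.** If $Z_{j-1}\cup\{j\}$ has $k+1$ members, the root deadline of round $j$ is
$$\min\{\,t_p+64\,d(p,q):\ p<q,\ \ p,q\in Z_{j-1}\cup\{j\}\,\}. \tag{4}$$
Otherwise there is no root deadline. We always choose $t_j$ to be at least $t_{j-1}$ and at least this deadline.

**Root update.** Once $t_j$ is chosen:

1. Insert $j$ with $\theta_j=t_j$, and prune.
2. Go through the roots once. If $q$ is still a root and $\theta_q<t_q+a_q/4$, then *renew* it by setting $\theta_q=t_q+a_q/2$, and prune.

**Lemma 7.** After every round $j$:

(a) Each request $i\le j$ has a *representative* $z\in Z_j$ with
$$d(i,z)\le t_j-t_i\qquad\text{and}\qquad t_z\ge t_i-(t_j-t_i).$$

(b) Any roots $p<q$ satisfy $64\,d(p,q)>t_j-t_p$.

(c) $|Z_j|\le k$.

*Proof.* Marks never decrease. Every root always satisfies
$$t_q\le\theta_q\le t_q+a_q/2. \tag{5}$$
At the end of a round it also satisfies $\theta_q\ge t_q+a_q/4$.

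(a) We maintain for each $i$ a root $z$ with $d(i,z)\le\theta_z-t_i$. Initially take $z=i$. Renewals preserve the inequality. If $z$ is deleted because of an arc $q\to z$, then
$$d(i,q)\le(\theta_z-t_i)+(\theta_q-\theta_z)=\theta_q-t_i,$$
so $q$ can replace $z$.

By (5), $\theta_z\le(t_z+t_j)/2\le t_j$, which gives the distance bound. Also $t_i\le\theta_z\le(t_z+t_j)/2$, which gives the bound on $t_z$.

(b) If $a_q\le a_p/4$, then (3) and (5) give
$$d(p,q)>\theta_q-\theta_p\ge a_p/2-a_q\ge a_p/4 .$$

Otherwise $a_q>a_p/4\ge0$. Then $\theta_q>t_q$, so $q$ has been renewed. Let $a'$ be its age at its last renewal. Since $t_q+a'/2=\theta_q\ge t_q+a_q/4$, we have $a'\ge a_q/2$. That renewal raised $\theta_q$ by more than $a'/4\ge a_q/8$.

Both $p$ and $q$ were roots just before that renewal and just after the ensuing pruning. Inequality (3) held at both moments, with the same value of $\theta_p$. So the increase in $\theta_q$ was less than $2d(p,q)$. Hence
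$$d(p,q)>a_q/16>a_p/64 .$$

(c) By induction, $|Z_{j-1}\cup\{j\}|\le k+1$. If equality holds, the pair attaining (4) has $t_j-t_p\ge64\,d(p,q)$. By (b), its two members cannot both survive. ∎

**Lemma 8.** If (C) holds before round $j$, then the root deadline of round $j$ is at most $64\,O_j$.

*Proof.* By Lemma 3(a), some pair $p<q$ in (4) satisfies
$$t_p+64\,d(p,q)\le64\,O_p+64(O_q-O_p)\le64\,O_j. \qquad ∎$$

## 5. Proof of Theorem 2

Let $t_j$ be the maximum of $t_{j-1}$ and the root deadline, if there is one. In round $j$, link every two members $p,q$ of $Z_{j-1}\cup\{j\}$ at height
$$\max\{a_p,a_q,d(p,q)\}-t_j,$$
and update the roots. Property (C) follows from Lemma 8 by induction.

**Property (A).** Let $i<j$ and $x=t_j-t_i$. For $i\le s<j$, let $z_s\in Z_s$ represent $i$. Then $d(i,z_s)\le x$ and $t_{z_s}\ge t_i-x$. Consider the sequence
$$i,\ z_i,\ z_{i+1},\ \dots,\ z_{j-1},\ j .$$
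Consecutive terms are equal or are linked in one of the rounds $i,\dots,j$. In that round their ages are at most $2x$, and their distance is at most $2x+d(i,j)$. So each link has height at most $2x+d(i,j)-t_i$. Thus (A) holds with $\alpha=2$ and $\beta=1$.

**Property (B).** Take a path of links of height at most $h$ after round $j$, and put $H=h+t_j$. Its links have length at most $H$, and its requests have age at most $H$. By Lemma 7, it is covered by $k$ balls of radius $H$. By Lemma 4, its endpoints are within $3kH$ of each other. Thus (B) holds with $\gamma=3k$.

Proposition 5 gives the ratio $3k^2(320k+2)\le963k^3$ and the additive term $6k\Sigma_0$. The root update takes $O(k^3)$ operations. Lemma 6 applies with $P_j=Z_j$, $n=k$ and $e=O(k^2)$. ∎

## 6. Proof of Theorem 1

We now make $\gamma$ constant. Proposition 5 lets us increase $\beta$ to $O(k)$ at the same time, at the cost of only a constant factor.

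To achieve this we would like to remember requests of age about $W$ to precision $W/k$, for every $W$. That would require unboundedly many scales. The roots identify $O(k\log k)$ scales where this precision is needed. At every other scale, the recent requests form widely separated groups, and we can link within each group freely.

### 6.1 Levels

A *level* is a number $W=2^\ell$ with $\ell\in\mathbb Z$. In round $j$, call $W$

- *separated* if no two members of $Z_j$ have distance in $(W,32W]$;
- *free* if no two members of $Z_j$ have distance in $(W,32kW]$;
- *busy* if it is not free.

Directly from these definitions,
$$W'\text{ free and }W'\le W\le kW'\quad\Longrightarrow\quad W\text{ separated}. \tag{6}$$

**Lemma 9.** In each round, $O(k\log k)$ levels are busy.

*Proof.* Take a minimum spanning tree of $Z_j$ under $d$. If $\lambda$ is the largest edge length on its path from $p$ to $q$, then $\lambda\le d(p,q)\le k\lambda$. So every busy level lies in $[\lambda/(32k),\,k\lambda)$ for one of at most $k-1$ edge lengths $\lambda$. Each such interval contains $O(\log k)$ levels. ∎

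### 6.2 The scheme

Each level $W$ has two sets of requests, both initially empty: a *snapshot* $Y_W$ and a *net* $E_W$. An entry of $E_W$ is *young* if its age is less than $W$.

Round $j$ has three steps.

**Step 1: clock.** Suppose $E_W$ had $2k$ young entries at the end of round $j-1$, the earliest being $p$. Then level $W$ has the *net deadline* $t_p+W$. Let $t_j$ be the maximum of $t_{j-1}$, the root deadline, and all net deadlines.

**Step 2: roots.** Update the roots. This determines which levels are free in round $j$.

**Step 3: links.** Process each level $W$ as follows. Every link created at level $W$ has height $2W-t_j$.

*If $W$ is free:*

1. Create a *long link* between distinct $p\in Y_W\cup E_W\cup\{j\}$ and $z\in Z_j$ whenever $\max\{a_p,a_z,d(p,z)\}\le2W$.
2. Set $Y_W=Z_j$ and $E_W=\varnothing$.

*If $W$ is busy:*

1. Remove from $E_W$ all entries of age greater than $2W$.
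2. Create a *long link* from $j$ to each $z\in Y_W$ with $\max\{a_z,d(j,z)\}\le2W$.
3. Create a *short link* from $j$ to each $p\in E_W$ with $d(j,p)\le2W/k$.
4. Insert $j$ into $E_W$ unless some young entry is within $W/k$ of $j$.

The snapshot of a busy level is left unchanged.

Both endpoints of a new link have age at most $2W$, so its height is admissible. Section 6.4 explains how to process all levels in finitely many operations.

**Lemma 10.**

(a) At the end of each round, $E_W$ has at most $2k$ young entries, and their pairwise distances exceed $W/k$.

(b) Consider a run of consecutive rounds in which $W$ is busy. At most $2k$ of the requests inserted into $E_W$ during this run have times in any given interval $(x,x+W]$.

(c) Property (C) holds.

*Proof.* (a) If entries $p<q$ are both young, then $p$ was a young entry when $q$ was inserted. Hence $d(p,q)>W/k$. Whenever a round ends with $2k$ young entries, the net deadline ensures that the earliest is no longer young in the next round. Each round inserts at most one entry.

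(b) When the last of these requests is inserted, all of them are still present and young. Apply (a).

(c) Use induction on $j$. Lemma 8 bounds the root deadline. For a net deadline $t_p+W$, part (a) and Lemma 3(b) give $W\le O_{j-1}-O_p$. Therefore
$$t_p+W\le64\,O_p+(O_{j-1}-O_p)\le64\,O_j. \qquad ∎$$

### 6.3 The two distance bounds

**Lemma 11.** Property (A) holds with $\alpha=4$ and $\beta=4k$.

*Proof.* Fix $i<j$ and a level $W$ with
$$t_j-t_i\le W\qquad\text{and}\qquad d(i,j)\le W/k .$$
In this proof, *connected* means equal or joined by a path of level-$W$ links created in rounds $i,\dots,j$. We show that $i$ and $j$ are connected.

We claim that after each round $s\in\{i,\dots,j\}$, request $i$ is connected to a *witness* $w$ that satisfies $t_w\ge t_i-W$ and one of the following:

- $w\in Y_W$ and $d(i,w)\le W$;
- $w\in E_W$ and $d(i,w)\le W/k$.

Any such witness has age at most $2W$ through round $j$. We prove the claim by induction on $s$.

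*Suppose $W$ is free in round $s$.* Let $z\in Z_s$ represent $i$. By Lemma 7(a), $d(i,z)\le W$ and $t_z\ge t_i-W$. If $s=i$, then $z$ is equal or linked to $i$. If $s>i$, the previous witness $w$ satisfies $d(w,z)\le2W$, so $z$ is equal or linked to $w$. In both cases $z$ belongs to the new snapshot and is a witness.

*Suppose $W$ is busy in round $s$.* If $s=i$, the round ends with a young entry within $W/k$ of $i$. This entry is equal or linked to $i$, so it is a witness. If $s>i$, the previous witness is retained. This proves the claim.

It remains to connect $j$ to a witness in round $j$. A witness in the snapshot is within $W+W/k\le2W$ of $j$. A witness in the net is within $2W/k$ of $j$. If $W$ is busy in round $j$, then $j$ is linked to the previous witness. If $W$ is free, then $j$ is equal or linked to the new one. So $i$ and $j$ are connected.

All the links used have height at most $2W-t_i$. Hence $m_j(i,j)+t_i\le2W$.

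Put $x=\max\{t_j-t_i,\ k\,d(i,j)\}$. If $x>0$, choose $W\in[x,2x)$. If $x=0$, let $W$ tend to zero. In both cases
$$m_j(i,j)+t_i\le4x\le4(t_j-t_i)+4k\,d(i,j). \qquad ∎$$

**Lemma 12.** Property (B) holds with $\gamma=57$.

*Proof.* Let $p\ne q$ and $h>m_j(p,q)$. Take a path from $p$ to $q$ whose links have height at most $h$. Put $H=h+t_j>0$, and choose the level $W$ with $H\le2W<2H$.

A link of this path created at level $W'$ in round $r$ satisfies
$$2W'+(t_j-t_r)\le H\le2W .$$
Therefore:

- every link of the path has level at most $W$ and length at most $2W$;
- every request on the path has age at most $2W$ in round $j$.

Let $s\le j$ be the last round in which $W$ was separated. It exists because every level is separated in round 1. Call a request on the path *early* if its index is at most $s$, and *late* otherwise.

**Early requests form separated groups.** By Lemma 7(a), each early request is within $2W$ of $Z_s$. Two members of $Z_s$ are at distance at most $W$ or more than $32W$. Hence
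$$\text{two early requests are at distance at most }5W\text{ or more than }28W. \tag{7}$$
In particular, being within $5W$ is a transitive relation on early requests.

**Late requests have a small cover.** Level $W$ is not separated in rounds $s+1,\dots,j$, so it is busy throughout them. Each late request $i$ is therefore within $W/k$ of an entry of $E_W$ that was young at the end of round $i$.

These entries were inserted during a single run of busy rounds, and their times lie in $(t_j-3W,\,t_j]$. By Lemma 10(b), there are at most $6k$ of them. So the late requests are covered by $6k$ balls of radius $W/k$.

**Links between late requests have length at most $2W/k$.** This is immediate for short links.

Consider a long link of level $W'\le W$. By construction, it has an endpoint $z\in Z_r$ for some round $r\le j$ in which $W'$ was free. Here $r$ is either the round that created the link or the round that took the snapshot.

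If $z$ is late, then $r\ge z>s$, so $W$ was not separated in round $r$. By (6), $W>kW'$. The link therefore has length at most $2W'<2W/k$.

**Conclusion.** By Lemma 4, a subpath consisting of late requests has endpoints at distance at most
$$6k\,(2W/k+2W/k)=24W .$$
If the path has no early request, this bounds $d(p,q)$.

Otherwise, successive early requests on the path are at distance at most $2W+24W+2W=28W$. By (7) and transitivity, all early requests on the path are within $5W$ of one another. Each endpoint of the path is within $26W$ of an early request. Thus
$$d(p,q)\le26W+5W+26W=57W<57H .$$
Let $h$ decrease to $m_j(p,q)$. ∎

By Lemmas 10–12, Proposition 5 applies with $\alpha=4$, $\beta=4k$ and $\gamma=57$. It gives the ratio
$$57k\,(576k+8k)=33288\,k^2$$
and the additive term $456k\Sigma_0$.

### 6.4 Time and memory

After round $j$, every free level has $Y_W=Z_j$ and $E_W=\varnothing$, so it needs no storage.

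A busy level has $|Y_W|\le k$. It also has $|E_W|\le6k$, by Lemma 10(b) and the removal of entries older than $2W$.

Let $P_j$ consist of $Z_j$ together with the snapshots and nets of the busy levels. By Lemma 9, all these data occupy $O(k^2\log k)$ words. Both $P_j$ and the endpoints of all links of round $j$ lie in $P_{j-1}\cup\{j\}$.

Computing the deadlines, updating the roots and listing the busy levels take $O(k^3)$ operations.

Call a level *exceptional* if it is busy in round $j-1$ or in round $j$. There are $O(k\log k)$ exceptional levels. We process each directly, in $O(k^2)$ operations.

At every other level $W$, Step 3 links distinct $p\in Z_{j-1}\cup\{j\}$ and $z\in Z_j$ exactly when
$$2W\ge x_{pz}:=\max\{a_p,a_z,d(p,z)\}.$$
Only the infimum of the heights matters for each of these $O(k^2)$ pairs.

- If $x_{pz}=0$, the infimum is $-t_j$.
- Otherwise, round $x_{pz}/2$ up to a power of two and double it until it is not exceptional. This gives the lowest applicable level, using one scan of the sorted list of exceptional levels.

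So the new links are described by $e=O(k^3\log k)$ weighted pairs, computed in $O(k^3\log k)$ operations. Lemma 6 with $n=O(k^2\log k)$ gives $O(k^3\log^2k)$ operations per request in total. This completes the proof of Theorem 1. ∎

## 7. What remains open

Theorem 1 leaves a factor of order $k$ between the efficient upper bound and the deterministic lower bound. Whether an efficient deterministic algorithm can be $O(k)$-competitive remains open.

Our algorithms use memory, and they perform more operations per request than Harmonic's $O(k)$. The results do not determine the competitive ratio of Harmonic or the best ratio of a memoryless algorithm.
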